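\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rs}{{\restriction}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\pp}{\mathbf p}

\title{On the range of the Borel reducibility Main Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compare isomorphism relations on models of size $\kappa$ without assuming $\kappa^{<\kappa}=\kappa$. If $\kappa^{\aleph_0}=\kappa$, whether $\kappa$ is regular or singular, then the isomorphism relation of every classifiable theory is strictly below that of every non-classifiable theory in Borel reducibility. The hypothesis cannot be dropped: consistently, the reduction fails at every uncountable $\kappa<2^{\aleph_0}$, even for a shallow classifiable theory and a stable theory with OCP.
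\end{abstract}

\section{Introduction}

Friedman, Hyttinen and Kulikov \cite{FHK14} proposed to compare countable complete theories by the Borel reducibility of their isomorphism relations $\cong_T$ on models of size $\kappa$. They asked whether Shelah's Main Gap is visible in this order. Is $\cong_T$ reducible to $\cong_{T'}$ whenever $T$ is classifiable (superstable with NDOP and NOTOP) and $T'$ is not?

Hyttinen and Moreno \cite{HM} proved this for inaccessible $\kappa$ when $T'$ is stable with the orthogonal chain property (OCP). Moreno \cite{Mo22} did the same for superstable $T'$ with S-DOP. A positive answer for all theories was shown consistent in \cite{HKM}, and Moreno \cite{Mo23} proved it when $\kappa=\lambda^+=2^\lambda$ and $2^{2^{\aleph_0}}\le\lambda=\lambda^{\aleph_1}$. Feldman and Moreno \cite{FM} treat inaccessible $\kappa$ when $T$ has fewer than $\kappa$ models of size $\kappa$ and $T'$ is unstable or superstable non-classifiable.

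All this work assumes $\kappa^{<\kappa}=\kappa$, so in particular $\kappa$ is regular. But $\cong_T$ and the Borel sets make sense for every uncountable $\kappa$ (compare \cite{HMV}), and Shelah's theorem concerns all of these cardinals. We show that much less is needed.

\begin{theorem*}[Corollary \ref{main}]
Suppose $\kappa^{\aleph_0}=\kappa$, $T$ is classifiable and $T'$ is not. Then $\cong_T$ is reducible to $\cong_{T'}$ by a function which is both continuous and Borel, and $\cong_{T'}$ is not Borel reducible to $\cong_T$.
\end{theorem*}

This covers every uncountable $\kappa=\kappa^{<\kappa}$, every cardinal $2^\mu$ with $\mu$ infinite, and singular cardinals such as $\beth_{\omega_1}$. One would like to have it for all uncountable $\kappa$. That is not provable. Let $T_\omega$ be the theory of $\omega^\omega$ with the relations $\eta\rs n=\xi\rs n$, $n<\omega$. It is stable and has OCP \cite{HM}.

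\begin{theorem*}[Theorem \ref{fail}]
There is a shallow classifiable theory $T_*$ for which the following is consistent with $2^{\aleph_0}$ arbitrarily large. For every uncountable $\kappa<2^{\aleph_0}$, $\cong_{T_*}$ is not Borel reducible to $\cong_{T_\omega}$.
\end{theorem*}

We do not settle the cardinals $\kappa>2^{\aleph_0}$ with $\kappa^{\aleph_0}>\kappa$. Under GCH these are the uncountable cardinals of countable cofinality.

The outline follows \cite{HM}: we approximate $\cong_T$, code the approximations in coloured trees, and build models from the trees. In \cite{FHK15,HM} the approximations live on initial segments of $\kappa$. Ours live on countable sets, as in Kueker \cite{Ku}. The idea of letting a free group of witnesses act by translations comes from Shelah and V\"ais\"anen \cite{SV}. Unwanted isomorphisms are destroyed by a Sierpi\'nski-style diagonalization, arranged as in Shelah's Black Box (see \cite{CG}). The negative result builds on the observation of \cite{BLS,LS} that ccc forcing can make models of a classifiable theory isomorphic.

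\medskip
Theories are complete, have infinite models, and have a countable relational vocabulary. Fix a bijection $\pi:\omega\times\kappa^{<\omega}\to\kappa$ such that each $\pi^{-1}[\alpha]$, $\alpha<\kappa$, is contained in some $\omega\times\beta^{<\omega}$, $\beta<\kappa$. An element $x\in2^\kappa$ codes the structure $\mathcal A_x$ on $\kappa$ whose $m$-th relation holds of a tuple $\bar\alpha$ of the right length iff $x(\pi(m,\bar\alpha))=1$. We write $x\cong_Ty$ if $\mathcal A_x,\mathcal A_y$ are isomorphic models of $T$, or neither is a model of $T$. The version on $\kappa^\kappa$ used in \cite{HM} is bireducible with this one by coordinatewise maps.

The \emph{Borel sets} form the least family which contains the sets $\{x\mid x(\alpha)=1\}$ and is closed under complements and unions of length $\kappa$. A function is \emph{Borel} if preimages of Borel sets are Borel. Continuity refers to the topology generated by the sets $\{x\mid\zeta\subseteq x\}$, $\zeta\in2^{<\kappa}$. If $\kappa^{<\kappa}=\kappa$, these are the usual notions. A function $R$ \emph{reduces} $E$ to $F$ if $xEy\Leftrightarrow R(x)FR(y)$.

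A \emph{code} is a well-founded tree $t\subseteq\kappa^{<\omega}$ containing all $\langle\alpha\rangle$, with its terminal nodes labelled by ordinals below $\kappa$. Given $x$, a terminal node with label $\beta$ has value $x(\beta)$. Any other node has value $1$ iff some immediate successor has value $0$. The code defines a function $R$, where $R(x)(\alpha)$ is the value of $\langle\alpha\rangle$. The functions with a code are exactly the Borel functions.

\section{Classifiable Theories}

In Sections 2--4 we assume $\kappa^{\aleph_0}=\kappa$. Fix a regular $\theta>2^\kappa$. For $\pp\in H_\theta$, a \emph{$\pp$-model} is a countable $N\prec H_\theta$ containing $\kappa$, $\pi$ and $\pp$. Its \emph{trace} is $N\cap\kappa$. We write $[\kappa]^\omega$ for the set of countably infinite subsets of $\kappa$.

\begin{definition}
An equivalence relation $E$ on $2^\kappa$ is \emph{approximable} if there are equivalence relations $E_u$ on $2^u$, for $u\in[\kappa]^\omega$, such that
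\[xEy\iff\{u\mid x\rs u\ E_u\ y\rs u\}\text{ contains a club of }[\kappa]^\omega.\]
It is \emph{strongly approximable} if there are equivalence relations $E_u$ and a parameter $\pp$ such that $xEy\Leftrightarrow x\rs u\ E_u\ y\rs u$ whenever $u$ is the trace of a $\pp$-model containing $x$ and $y$.
\end{definition}

The traces of $\pp$-models containing $x,y$ include a club, so the second property implies the first.

We begin with trees. A \emph{labelled tree on $u\subseteq\kappa$} is a nonempty $S\subseteq u^{<\omega}$, closed under initial segments, with a labelling $S\to\kappa$. For a labelled tree $S$ on $\kappa$, let $S\rs u=S\cap u^{<\omega}$ with the same labels.

\begin{lemma}\label{trees}
For each $u\in[\kappa]^\omega$ there is an equivalence relation $\approx_u$ on the labelled trees on $u$ with the following property. If $S,S'$ are labelled trees on $\kappa$ and $u$ is the trace of an $(S,S')$-model $N$, then $S\cong S'$ iff $S\rs u\approx_uS'\rs u$.
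\end{lemma}
\begin{proof}
Define equivalence relations $\sim_\gamma$ on nodes of labelled trees. Let $s\sim_0s'$ if the labels agree, and take intersections at limits. Let $s\sim_{\gamma+1}s'$ if $s\sim_\gamma s'$ and, for every node $t$, the sets $\{\alpha\mid s^\frown\alpha\sim_\gamma t\}$ and $\{\alpha\mid s'^\frown\alpha\sim_\gamma t\}$ have the same cardinality. On the nodes of $S$ and $S'$ these relations stabilize before $\kappa^+$. Building an isomorphism level by level, we see that $S\cong S'$ iff the roots are $\sim_\gamma$-equivalent for all $\gamma$.

For $X\subseteq u$ let $\|X\|_u=|\beta|$, where $\beta$ is the unique element of $u\cup\{\kappa\}$ with $\otp(u\cap\beta)=\otp(X)$. Define $\sim^u_\gamma$ on nodes of labelled trees on $u$ in the same way, with $\|\cdot\|_u$ in place of cardinality. Two trees are $\approx_u$-equivalent if their roots are $\sim^u_\gamma$-equivalent for all $\gamma$.

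If $X\in N$ is a subset of $\kappa$, then its increasing enumeration is in $N$, so $\|X\cap u\|_u=|X|$. It follows by induction on $\gamma\in N\cap\kappa^+$ that
\[s\sim_\gamma s'\iff s\sim^u_{\otp(N\cap\gamma)}s'\]
for all nodes $s,s'$ of $S\rs u$ or $S'\rs u$. Indeed, by elementarity a failure at a successor step is witnessed by a node $t\in N$, and a failure at a limit step by a smaller ordinal in $N$. The stage at which the $\sim_\gamma$ stabilize on $S,S'$ belongs to $N$. Hence the $\sim^u_\gamma$ stabilize on the restricted trees at the corresponding stage, and the lemma follows.
\end{proof}

Let $T$ be classifiable and $M\models T$. Stability-theoretic notions are taken in $T^{eq}$. Recall that $A\prec M$ is an \emph{na-substructure} if every formula over $A$ with a solution in $M\setminus A$ has, for each finite $F\subseteq A$, a solution in $A\setminus\operatorname{acl}(F)$. Every model has a countable na-substructure.

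A \emph{chain} is a sequence $A_0\subseteq\dots\subseteq A_k$ of countable na-substructures of $M$ such that each $\operatorname{tp}(A_{i+1}/A_i)$ has weight one and, for $i>0$, is orthogonal to $A_{i-1}$. A \emph{component} over this chain is a $B$ such that $(A_0,\dots,A_k,B)$ is a chain. It is dominated over $A_k$ by an element of $B$ with regular type. We call $B$ \emph{trivial} if that type is trivial.

\begin{fact}\label{decomp}
\begin{enumerate}
\item The $A_k$-independent sets of components are the independent sets of a pregeometry. This pregeometry is the direct sum of its trivial and non-trivial parts. On trivial components, forking is an equivalence relation and independence is pairwise independence.
\item There is no component over a chain whose last term is a non-trivial component.
\item Let $(A_s)_s$ be a tree of models of height at most $\omega$ whose finite branches are chains. Suppose the immediate successors of every node form a maximal independent set of components. Then the tree is independent, and $M$ is prime and minimal over its union.
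\end{enumerate}
\end{fact}

Item 1 is the dimension theory of regular types \cite[V]{Sh}, applied to each non-orthogonality class. Item 2 expresses that under NDOP non-trivial regular types have depth $0$ \cite[X, \S7]{Sh}. Item 3 is the decomposition theorem of Shelah and Buechler \cite{SB}, as stated in \cite[Theorem 2.3]{HHL}. The trees in the next proof are a form of Shelah's invariants \cite[XIII]{Sh}.

\begin{theorem}\label{class}
If $T$ is classifiable, then $\cong_T$ is strongly approximable.
\end{theorem}
\begin{proof}
Fix a list $(e_\alpha)_{\alpha<\kappa}$ of $\kappa^\omega$. Code the complete types of finite sequences of $\omega$-tuples by distinct nonzero ordinals below $\kappa$. Let $\pp$ consist of $T$, the list and the coding.

Suppose $\mathcal A_x\models T$. Call $\bar\alpha=(\alpha_0,\dots,\alpha_k)$ a chain if the ranges of the $e_{\alpha_i}$ form a chain in $\mathcal A_x$. Its \emph{type} is the code of $\operatorname{tp}(e_{\alpha_0},\dots,e_{\alpha_k})$. Call $\beta$ a component over $\bar\alpha$ if $\bar\alpha^\frown\beta$ is a chain. Order these components first by the type of $\bar\alpha^\frown\beta$ and then by $\beta$. Those which are not in the closure of their predecessors form a basis $B(\bar\alpha)$ of the pregeometry.

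We define a labelled tree $S_x$ on $\kappa$. Some nodes represent chains and are labelled by their types. The other nodes have label $0$.
\begin{itemize}
\item The root has label $0$. Its successors are the chains $\langle\alpha_0\rangle$, which represent themselves.
\item If $s$ represents $\bar\alpha$, its successors are the nodes $s^\frown\beta$ with $\beta\in B(\bar\alpha)$.
\item If this $\beta$ is non-trivial, then $s^\frown\beta$ represents $\bar\alpha^\frown\beta$. By Fact \ref{decomp}(2) it is terminal.
\item If $\beta$ is trivial, then $s^\frown\beta$ has label $0$. Its successors are the nodes $s^\frown\beta^\frown\gamma$, where $\gamma$ is a component over $\bar\alpha$ that forks with $\beta$. Such a node represents $\bar\alpha^\frown\gamma$.
\end{itemize}
If $\mathcal A_x\not\models T$, let $S_x$ consist of the root alone.

\begin{claim}
$x\cong_Ty$ iff $S_x\cong S_y$.
\end{claim}
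\noindent\emph{Proof of the claim.} We may assume that both structures are models of $T$. The trivial members of $B(\bar\alpha)$ correspond bijectively to the forking classes of trivial components. The number of non-trivial members of a given type is the dimension of the components of that type over the components of earlier types. These data do not depend on the order of the indices. So an isomorphism of the models yields, level by level, an isomorphism of the trees.

Conversely, let $f:S_x\cong S_y$. Form a subtree of $S_x$, starting from the root, by keeping one successor of each node with label $0$ and all successors of the other nodes. The chains represented in this subtree form a tree of models as in Fact \ref{decomp}(3). So do the chains represented in its image under $f$. Corresponding chains have the same type, and both trees are independent. By stationarity, the enumerations define an elementary bijection between the two unions. By primeness and minimality it extends to an isomorphism $\mathcal A_x\cong\mathcal A_y$.\hfill$\square_{\text{Claim}}$

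\medskip
Let $N$ be a $\pp$-model with trace $u$, and let $x\in N$. Then $S_x\in N$. We check that $S_x\rs u$ depends only on $u$ and $x\rs u$. These determine the elementary substructure $\mathcal A_x\rs u$, which contains $\ran e_\alpha$ for every $\alpha\in u$. So they determine the types of the tuples $e_\alpha$ with $\alpha\in u$, and hence forking, weight, orthogonality and triviality. By elementarity, such a $\ran e_\alpha$ is an na-substructure of $\mathcal A_x$ iff it is one of $\mathcal A_x\rs u$. Finally, let $\bar\alpha$ and $\beta$ be in $u$. If $\beta$ is in the closure of finitely many earlier components, then these can be found in $u$. So $B(\bar\alpha)\cap u$ is determined as well.

We can therefore write $S_x\rs u=S(u,x\rs u)$. For pairs $(u,a)$ which do not arise in this way, let $S(u,a)$ be the root alone. Put $a\,E_u\,b$ iff $S(u,a)\approx_uS(u,b)$. The claim and Lemma \ref{trees} finish the proof.
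\end{proof}

The next lemma will make our reductions strict.

\begin{lemma}\label{strict}
If $F$ is strongly approximable, then some strongly approximable equivalence relation is not Borel reducible to $F$.
\end{lemma}
\begin{proof}
Represent each code by the set of its nodes and its (terminal node, label) pairs. Through a fixed bijection with $\kappa$, this set becomes an element $x\in2^\kappa$. Write $R_x$ for the function it defines. The constant sequence $\bar0$ represents no code. Let
\[Z=\{\bar0\}\cup\{x\mid x\text{ represents a code and not }R_x(x)\,F\,R_x(\bar0)\},\]
and let $xEy$ iff $x\in Z\Leftrightarrow y\in Z$. If $R_x$ reduced $E$ to $F$, we would have
\[x\in Z\iff xE\bar0\iff R_x(x)\,F\,R_x(\bar0)\iff x\notin Z.\]
So $E$ is not Borel reducible to $F$.

Let $\pp$ contain the bijection and the parameter for $F$. Suppose $N,N'$ are $\pp$-models with the same trace $u$, and $x\in N$, $x'\in N'$ satisfy $x\rs u=x'\rs u$. It suffices to show that $x\in Z$ iff $x'\in Z$.

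Clearly $x=\bar0$ iff $x'=\bar0$. By elementarity, $x$ represents a code iff $x\rs u$ represents a code with $u$ in place of $\kappa$. In particular, if the tree has an infinite branch, then it has one inside $u$. The same holds for $x'$. Suppose that both represent codes. Induction on their common restriction to $u$, again using elementarity, gives
\[R_x(x)\rs u=R_{x'}(x')\rs u\quad\text{and}\quad R_x(\bar0)\rs u=R_{x'}(\bar0)\rs u.\]
The left-hand sides are restrictions of elements of $N$, and the right-hand sides of elements of $N'$. As $F$ is strongly approximable, $x\in Z$ iff $x'\in Z$.
\end{proof}

\section{Coloured Trees}

Fix an approximable relation $E$, with approximations $E_u$. We construct one tree $K$, and a colouring of it for each $x\in2^\kappa$.

For nonempty countable $u\subseteq\kappa$, let $G_u$ be the free abelian group on the triples $(a,b,h)$ with $a,b\in2^u$ and $h:[u]^{<\omega}\to\kappa$. Let $G_\emptyset=0$. For $v\subseteq u$, restriction of triples induces a homomorphism $z\mapsto z\rs v$ from $G_u$ onto $G_v$. For each finite $v$, fix a translation invariant linear order on $G_v$.

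\begin{definition}
Let $K=\{(s,z)\mid s\in\kappa^{\le\omega},\ z\in G_{\ran s}\}$. The predecessor of $(s,z)$ at level $n$ is
\[(s,z)\rs n=(s\rs n,\ z\rs\ran(s\rs n)).\]
The immediate successors $(s,z)$ of a node at level $n$ are ordered first by $s(n)$ and then by $z$. The nodes at level $\omega$ are the \emph{leaves}. Let $W_0$ be the set of leaves $(\eta,z)$ with $\ran\eta$ finite.
\end{definition}

Since $\kappa^{\aleph_0}=\kappa$, we have $|K|=\kappa$. Finitely many distinct triples over $u$ have distinct restrictions to every large enough finite subset of $u$. Hence a leaf is determined by its predecessors. Every node at a finite level lies below a member of $W_0$.

For $u\in[\kappa]^\omega$, let $V_u$ be the free abelian group on the $E_u$-classes $[a]$. Define a homomorphism $\partial_u:G_u\to V_u$ by
\[\partial_u(a,b,h)=\begin{cases}0&\text{if }\ran h\subseteq u,\\ [b]-[a]&\text{otherwise.}\end{cases}\]

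\begin{definition}
Let $(\eta,z)$ be a leaf with $u=\ran\eta$ infinite, and let $x\in2^v$ for some $v\supseteq u$. The \emph{colour} of the leaf is $c_x(\eta,z)=[x\rs u]-\partial_uz$.
\end{definition}

\begin{lemma}\label{translate}
If $xEy$, then there is an automorphism $\sigma$ of the ordered tree $K$ which fixes first coordinates and satisfies $c_y\circ\sigma=c_x$.
\end{lemma}
\begin{proof}
By Kueker's theorem \cite{Ku}, there is $h:[\kappa]^{<\omega}\to\kappa$ such that $x\rs u\ E_u\ y\rs u$ for every $u\in[\kappa]^\omega$ closed under $h$. Let $g_u$ be the generator $(x\rs u,y\rs u,h\rs[u]^{<\omega})$ of $G_u$, and let $g_\emptyset=0$. Then $g_u\rs v=g_v$. So $\sigma(s,z)=(s,z+g_{\ran s})$ is an automorphism of the ordered tree.

For infinite $u$ we have $\partial_ug_u=[y\rs u]-[x\rs u]$. This is the definition if $u$ is not closed under $h$, and otherwise both sides are $0$. Hence $c_y(\eta,z+g_u)=c_x(\eta,z)$ when $\ran\eta=u$.
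\end{proof}

We say that a leaf \emph{passes through} $N$ if all its proper predecessors belong to $N$.

\begin{lemma}\label{colour}
Let $N$ be a $K$-model with trace $u$. If $(\eta,z)$ passes through $N$ and $\ran\eta=u$, then $c_x(\eta,z)=[x\rs u]$ for every $x$.
\end{lemma}
\begin{proof}
Let $(a,b,h)$ occur in $z$ with a nonzero coefficient. For large $n$, put $v=\ran(\eta\rs n)$. The triples occurring in $z$ have distinct restrictions to $v$, so the restriction of $(a,b,h)$ occurs in $z\rs v\in N$. Thus the finite function $h\rs[v]^{<\omega}$ belongs to $N$, and its values lie in $u$. This holds for all large $n$, so $\ran h\subseteq u$. Therefore $\partial_uz=0$.
\end{proof}

\section{Non-classifiable Theories}

Fix a non-classifiable theory $T'$. We use Ehrenfeucht--Mostowski models $EM(I)$. Such a model is the Skolem hull of finite tuples $a_i$, $i\in I$. The type of $(a_{i_1},\dots,a_{i_k})$ in the expanded vocabulary depends only on the quantifier-free type of $(i_1,\dots,i_k)$, according to a fixed template. Isomorphisms between models of $T'$ always refer to the vocabulary of $T'$.

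\begin{fact}[{\cite[VII, \S3]{Sh}, \cite{Sh87}}]\label{unsup}
Suppose $T'$ is unsuperstable. There are formulas $\varphi_n$ of $T'$ and a template in a countable vocabulary, for trees with $\omega+1$ levels, with the following property. For every leaf $\nu$ and every node $t$ at level $n$, $\varphi_n(a_\nu,a_t)$ holds iff $t=\nu\rs n$. Here trees carry the tree order, the levels, the meet and the lexicographic order.
\end{fact}

\begin{fact}\label{dop}
Suppose $T'$ is superstable and non-classifiable. Then there is a condition $\varphi(x,y)$ on finite tuples such that for every $\lambda$ some model has tuples $(a_\alpha)_{\alpha<\lambda}$ with $\varphi(a_\alpha,a_\beta)\Leftrightarrow\alpha<\beta$. It has one of the following forms, where $q$ is a type over $\emptyset$ in finitely many variables.
\begin{itemize}
\item (OTOP) There is $c$ with $q(x,y,c)$.
\item (DOP) There is $c$ with $q(x,y,c)$ such that $p_c$ has uncountable dimension. Here $q$ determines $\operatorname{tp}(c)$, and $p_c$ is the copy over $c$ of a fixed stationary non-algebraic type.
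\end{itemize}
\end{fact}

The first form is the definition of OTOP. The second is provided by the construction in \cite[X 2.5]{Sh}; see also \cite[Theorem 2.3]{HaM}. In both cases $\varphi$ asserts the existence of at most $\aleph_1$ elements satisfying a set of first-order formulas. So $\varphi$ is preserved by elementary embeddings. The next lemma is known \cite{Sh87,HT}, and we include the argument for this particular $\varphi$.

\begin{lemma}\label{order}
In the situation of Fact \ref{dop} there is a template for linear orders, in a vocabulary of size at most $\aleph_1$, such that for distinct $i,j\in I$ we have $EM(I)\models\varphi(a_i,a_j)$ iff $i<j$.
\end{lemma}
\begin{proof}
Take the model for $\lambda=\beth_{(2^{\aleph_1})^+}$. Add functions giving the witnesses for $\varphi(a_\alpha,a_\beta)$ when $\alpha<\beta$. In the DOP case add also functions $g_n$, $n<\omega$, such that whenever $p_c$ has countable dimension, the $g_n(c)$ list the coordinates of a maximal independent set of its realizations. Then add Skolem functions.

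For $\alpha>\beta$ the model omits a certain type over $a_\alpha a_\beta$. In the OTOP case it is $q(a_\alpha,a_\beta,z)$. In the DOP case it says that $q(a_\alpha,a_\beta,z)$ holds and that $w$ realizes the non-forking extension of $p_z$ to $z\cup\{g_n(z)\mid n<\omega\}$. This is a type in $(z,w)$ by definability of stationary types.

The Erd\H os--Rado theorem gives a template in which each finite increasing tuple has the type of an increasing tuple of the $a_\alpha$. So $EM(I)$ has the witnesses when $i<j$, and omits the type when $i>j$. In the DOP case this omission refutes $\varphi$, because an uncountable Morley sequence in $p_c$ has a member independent over $c$ from any given countable set.
\end{proof}

We now choose an index structure $I$ with a projection $\rho:I\to K$. If $T'$ is unsuperstable, let $I=K$ and let $\rho$ be the identity.

If $T'$ is superstable, order $K$ lexicographically, with each node preceding its extensions. Let $L$ be the lexicographic order of the eventually zero $\omega$-sequences from the linear order $K+\{0\}+K$. Then $L$ is dense, has no endpoints, and each of its nonempty open intervals contains a copy of $K\times L$. Let $I=K\times L$, ordered lexicographically, and let $\rho$ be the first projection. Identify $t\in K$ with $(t,\bar0)$, and let $\varphi_n(x,y)$ be $\varphi(y,x)$ for all $n$.

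In both cases put $M=EM(I)$. For a set $W$ of leaves, let $I_W$ consist of those $i$ for which $\rho(i)$ is in $W$ or at a finite level. Let $M_W\prec M$ be the Skolem hull of $\{a_i\mid i\in I_W\}$. It has size $\kappa$. An automorphism of the ordered tree $K$ taking $W$ onto $W'$ induces an isomorphism $M_W\cong M_{W'}$.

\begin{lemma}\label{abs}
For tuples from $M_W$, $\varphi_n$ holds in $M_W$ iff it holds in $M$. Its truth at a tuple of terms $\tau(a_{\bar\imath})$ depends only on $\tau$ and the quantifier-free type of $\bar\imath$.
\end{lemma}
\begin{proof}
Only the superstable case needs proof. Every nonempty open interval of $I_W$, bounded or not, contains a copy of $I$. So every order preserving map from a finite subset of $I$ into $I_W$ extends to an embedding of $I$ into $I_W$. This induces an elementary embedding $M\to M_W$. Both it and the inclusion $M_W\to M$ preserve $\varphi$, and the two assertions follow.
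\end{proof}

From now on $\varphi_n$ is evaluated in $M$. A set of formulas is \emph{realized in $M_W$} if a tuple from $M_W$ satisfies it in $M$.

Let $\nu=(\eta,0)$ be a leaf. For $n>0$ let $\nu_n^+$ be obtained from $\nu\rs n$ by adding $1$ to the last entry of $\eta\rs n$, keeping the second coordinate $0$. It has the same immediate predecessor as $\nu\rs n$ and is larger. Put
\[\Sigma_\nu(x)=\{\varphi_n(x,a_{\nu\rs n}),\ \neg\varphi_n(x,a_{\nu_n^+})\mid 0<n<\omega\}.\]
Let $\pp$ list $K$, $I$, $\rho$, the expanded model $M$, the map $i\mapsto a_i$, and bijections of $\kappa$ with $K$ and with $M$.

\begin{lemma}\label{models}
Let $W$ range over the sets of leaves containing $W_0$.
\begin{enumerate}
\item $\Sigma_\nu$ is realized in $M_W$ iff $\nu\in W$.
\item For every $m\in M$ there is a finite set of leaves $w(m)$ such that $m\in M_W$ iff $w(m)\subseteq W$.
\item Let $N$ be a $\pp$-model and $\Sigma(x)$ a set of instances of the $\varphi_n$ and their negations, with parameters in $M\cap N$. If $\Sigma$ is realized in $M_W$, then it is realized in $M_{W_0\cup w}$ for a finite set $w\subseteq W\setminus W_0$ of leaves passing through $N$.
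\end{enumerate}
\end{lemma}
\begin{proof}
1. If $\nu\in W$, then $a_\nu$ realizes $\Sigma_\nu$. Suppose $\nu\notin W$, and let $\bar\imath$ be a finite tuple from $I_W$. For large $n$, no entry of $\rho(\bar\imath)$ extends $\nu\rs(n-1)$. Then $\nu\rs n$ and $\nu_n^+$ have the same quantifier-free type over $\bar\imath$. By Lemma \ref{abs}, no $\tau(a_{\bar\imath})$ realizes $\Sigma_\nu$.

For the other items we use the following observation. Let $\bar\imath$ be a finite tuple from $I$, let $J\subseteq I$, and let $\mu$ be a leaf. Suppose that for some $n$ no member of $\rho[J]$ extends $\mu\rs n$. Increase $n$ so that no entry of $\rho(\bar\imath)$ other than $\mu$ extends $\mu\rs n$. Choose $\mu'\in W_0$ above $\mu\rs n$. Replacing $\mu$ by $\mu'$ throughout $\bar\imath$, and keeping any $L$-coordinates, does not change the quantifier-free type of $\bar\imath$ over $J$.

2. Let $w(m)$ be a minimal finite set with $m\in M_{W_0\cup w(m)}$. Write $m=\tau(a_{\bar\imath})$ with $\bar\imath$ in $I_{W_0\cup w(m)}$. Suppose that also $m=\tau'(a_{\bar\jmath})$ with $\bar\jmath$ in $I_W$, and that $\mu\in w(m)\setminus W$. Apply the observation with $J=\bar\jmath$. The equation $\tau(a_{\bar\imath})=\tau'(a_{\bar\jmath})$ survives the replacement, which contradicts minimality.

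3. The parameters are terms in the $a_j$ with $j\in J=I\cap N$. Let $\tau(a_{\bar\imath})$ realize $\Sigma$, with $\bar\imath$ in $I_W$. If a leaf $\mu$ in $\rho(\bar\imath)$ does not pass through $N$, then some $\mu\rs n$ is not in $N$, and so no node in $N$ extends it. Replace these leaves one at a time by members of $W_0$. By Lemma \ref{abs}, the resulting tuple still realizes $\Sigma$.
\end{proof}

It remains to decide which leaves to keep for a given $x$. Let $\mathcal C$ be the set of traces of $\pp$-models. If $N$ is a $\pp$-model with trace $u$, then $M^u=M\cap N$ depends only on $u$. So does the set $B^u$ of leaves passing through $N$.

\begin{definition}
A \emph{trap} is a tuple $t=(u,a,b,f)$, where $u\in\mathcal C$, the functions $a,b\in2^u$ are not $E_u$-equivalent, and $f:M_\emptyset\cap M^u\to M^u$. We write $u_t$ for its first entry.
\end{definition}

For each $u$ there are at most $2^{\aleph_0}$ traps, and there are $2^{\aleph_0}$ sequences with range $u$. So we can choose pairwise disjoint sets $O_t\subseteq\kappa^\omega$ of size $2^{\aleph_0}$, with $\ran\eta=u_t$ for all $\eta\in O_t$. For $t=(u,a,b,f)$ and $\eta\in O_t$, put $d(\eta)=[a]\in V_u$. For $v\subseteq\kappa$ and $x\in2^v$, let
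\[Y(x)=\Big\{(\eta,z)\in K\ \Big|\ \eta\in\bigcup_tO_t,\ \ran\eta\subseteq v,\ c_x(\eta,z)=d(\eta)\Big\}.\]

Let $t=(u,a,b,f)$ and $\eta\in O_t$. The parameters of $\Sigma_{(\eta,0)}$ lie in the domain of $f$. A \emph{support for $\eta$} is the set of first coordinates of a finite $w\subseteq Y(b)\cap B^u$ such that $f(\Sigma_{(\eta,0)})$ is realized in $M_{W_0\cup w}$. The members of a support have range contained in $u$. The essential point is that
\begin{equation}\label{disj}
\text{every support for $\eta$ is disjoint from $O_t$.}
\end{equation}
Indeed, if $(\eta',z)\in B^u$ and $\eta'\in O_t$, then $c_b(\eta',z)=[b]\ne[a]=d(\eta')$ by Lemma \ref{colour}.

\begin{lemma}\label{diag}
There is $D\subseteq\kappa^\omega$ such that for every trap $t$ some $\eta\in O_t$ satisfies
\[\eta\in D\iff\text{no support for $\eta$ is contained in $D$.}\]
\end{lemma}
\begin{proof}
Enumerate $\mathcal C$ as $(v_\xi)_\xi$, and let $\xi(t)$ be the least $\xi$ with $u_t\subseteq v_\xi$. At most $2^{\aleph_0}$ traps have a given value of $\xi(t)$. Well-order the traps first by $\xi(t)$, and then in order type at most $2^{\aleph_0}$ within each block. If $t'$ precedes $t$ and $u_t\subseteq u_{t'}$, then $\xi(t)\le\xi(t')$, so the two traps are in the same block. Hence for each $t$ there are fewer than $2^{\aleph_0}$ such $t'$.

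We go through the traps in this order. At stage $t$ we put into $D$ finitely many sequences with range contained in $u_t$, and we may forbid one member of $O_t$ from ever entering $D$. By the previous paragraph, at stage $t$ we can choose $\eta\in O_t$ which is not yet in $D$. It has not been forbidden, since the sets $O_t$ are disjoint.

If some support for $\eta$ has no forbidden member, put that support into $D$ and forbid $\eta$. This is possible by (\ref{disj}). Otherwise put $\eta$ into $D$; in this case no support for $\eta$ will ever be contained in $D$. Either way the equivalence holds at the end.
\end{proof}

For $x\in2^\kappa$ define
\[W(x)=W_0\cup\{(\eta,z)\in Y(x)\mid\eta\in D\}.\]

\begin{theorem}\label{iso}
$xEy$ iff $M_{W(x)}\cong M_{W(y)}$.
\end{theorem}
\begin{proof}
If $xEy$, the automorphism of Lemma \ref{translate} takes $W(x)$ onto $W(y)$. So the models are isomorphic.

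Suppose that $xEy$ fails and $F:M_{W(x)}\to M_{W(y)}$ is an isomorphism. The set of $u$ for which $x\rs u$ and $y\rs u$ are not $E_u$-equivalent is stationary. So it contains the trace $u$ of a $\pp$-model $N$ with $F\in N$. Then
\[t=(u,\ x\rs u,\ y\rs u,\ F\rs(M_\emptyset\cap N))\]
is a trap. Take $\eta\in O_t$ as in Lemma \ref{diag}, and let $\nu=(\eta,0)$. Since $c_x(\nu)=[x\rs u]=d(\eta)$, we have $\nu\in Y(x)$. By Lemma \ref{models}(1),
\[\Sigma_\nu\text{ is realized in }M_{W(x)}\iff\eta\in D.\]
On the other hand $Y(y)\cap B^u=Y(y\rs u)\cap B^u$. So by Lemma \ref{models}(3),
\[F(\Sigma_\nu)\text{ is realized in }M_{W(y)}\iff\text{some support for $\eta$ is contained in $D$}.\]
By Lemma \ref{abs}, $F$ preserves each $\varphi_n$ and its negation, so the two left-hand sides are equivalent. This contradicts the choice of $\eta$.
\end{proof}

\begin{corollary}\label{reduce}
Suppose $\kappa^{\aleph_0}=\kappa$ and $T'$ is non-classifiable. Every approximable equivalence relation is reducible to $\cong_{T'}$ by a function $R$ which is continuous and Borel. Each coordinate of $R(x)$ depends on a fixed countable set of coordinates of $x$.
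\end{corollary}
\begin{proof}
Whether $(\eta,z)\in W(x)$ depends only on $x\rs\ran\eta$. By Lemma \ref{models}(2), whether a given $m$ is in $M_{W(x)}$ depends on countably many coordinates of $x$. Partition $M$ into countably infinite sets $H_i$, $i<\kappa$, each with at most one element outside $M_\emptyset$. Then $H_i\cap M_{W(x)}$ is infinite, and it depends only on $x\rs u_i$ for some countable $u_i$.

As $\operatorname{cf}\kappa>\omega$, each $u_i$ is bounded. Reorder the indices by $\max(i,\sup u_i)$ and then by $i$. Proper initial segments of this order have size less than $\kappa$, so it has type $\kappa$. After reindexing, $\bigcup_{i<\alpha}u_i$ is bounded for every $\alpha<\kappa$.

Fix an order of type $\omega$ on each $H_i$, and identify the $n$-th element of $H_i\cap M_{W(x)}$ with the ordinal $\omega\cdot i+n$. Let $R(x)$ code the resulting copy of $M_{W(x)}$, with unused coordinates set to $0$. By Theorem \ref{iso}, $R$ is a reduction. Each coordinate of $R(x)$ depends on countably many coordinates of $x$. Since $2^{\aleph_0}\le\kappa$, $R$ is Borel. By the choice of $\pi$, each $R(x)\rs\alpha$ depends on a bounded part of $x$, so $R$ is continuous.
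\end{proof}

\begin{corollary}\label{main}
Suppose $\kappa^{\aleph_0}=\kappa$, $T$ is classifiable and $T'$ is not. Then $\cong_T$ is reducible to $\cong_{T'}$ by a continuous Borel function, and $\cong_{T'}$ is not Borel reducible to $\cong_T$.
\end{corollary}
\begin{proof}
The reduction comes from Theorem \ref{class} and Corollary \ref{reduce}. By Lemma \ref{strict}, some approximable relation is not Borel reducible to $\cong_T$. It is Borel reducible to $\cong_{T'}$, and Borel functions are closed under composition.
\end{proof}

\section{Cardinals Below the Continuum}

We now drop the assumption $\kappa^{\aleph_0}=\kappa$. A forcing is \emph{Knaster} if every uncountable family of conditions has an uncountable pairwise compatible subfamily. It has \emph{precaliber $\aleph_1$} if the subfamily can be chosen so that any finitely many members have a common extension. Both properties are preserved by two-step and finite support iterations. We show that $T_\omega$ cannot distinguish these two properties, while a suitable classifiable theory can.

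In a model of $T_\omega$, denote the given equivalence relations by $\equiv_n$. The relation $\equiv_0$ has one class. Let $\equiv_\omega$ be their intersection, and let $\equiv_{\omega+1}$ be equality.

\begin{lemma}\label{knaster}
Let $X,Y\models T_\omega$. If a Knaster forcing $\mathbb P$ forces $X\cong Y$, then so does a forcing $\mathbb Q$ with precaliber $\aleph_1$ and size at most $|X|+|Y|$.
\end{lemma}
\begin{proof}
Assume $X$ and $Y$ are disjoint, and fix a name $\dot f$ for an isomorphism. Join $s\in X$ and $t\in Y$ by an edge if some condition forces $\dot f(s)=t$. Write $s\approx t$ if they are connected by a path. Let $\mathbb Q$ consist of the finite partial maps $\sigma:X\to Y$ which preserve $\equiv_\ell$ and its negation for all $\ell\le\omega+1$, and satisfy $s\approx\sigma(s)$. It is ordered by extension.

\emph{Precaliber.} Consider $\aleph_1$ conditions. By thinning out, we may assume that they have the form $\sigma_\xi=\{(s^i_\xi,t^i_\xi)\mid i<k\}$, and that $s^i_\xi$ is joined to $t^i_\xi$ by a path whose length depends only on $i$. Choose a condition of $\mathbb P$ witnessing each edge. Applying the Knaster property finitely many times, we may assume that witnesses in the same position are compatible for any two indices $\xi,\zeta$. Following the two paths edge by edge, we get for all $i$ and $\ell$
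\begin{equation}\label{same}
s^i_\xi\equiv_\ell s^i_\zeta\iff t^i_\xi\equiv_\ell t^i_\zeta.
\end{equation}

Thin out again so that, for one $m<\omega$, $s^i_\xi\equiv_ms^j_\xi$ always implies $s^i_\xi\equiv_\omega s^j_\xi$. The same then holds for the $t$'s. For each $\ell\in\{0,\dots,m,\omega,\omega+1\}$, arrange that the sets of $\equiv_\ell$-classes of the $s^i_\xi$, $i<k$, form a $\Delta$-system in which each class of the root occurs at the same positions $i$ for all $\xi$. Do the same for the $t$'s. Then for $\xi\ne\zeta$ and these $\ell$,
\begin{equation}\label{cross}
s^i_\xi\equiv_\ell s^j_\zeta\iff s^i_\xi\equiv_\ell s^j_\xi\ \text{ and }\ s^j_\xi\equiv_\ell s^j_\zeta.
\end{equation}
For $m<\ell<\omega$, (\ref{cross}) follows from the case $\ell=m$ and the choice of $m$. The $t$'s satisfy (\ref{cross}) as well. By (\ref{same}) and (\ref{cross}), any finite union of the $\sigma_\xi$ is a condition.

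\emph{The generic map is a bijection.} By symmetry it suffices to add a given $s\notin\dom\sigma$ to the domain of a condition $\sigma$. Every point lies on an edge, so we may assume $\sigma\ne\emptyset$. Pass to an extension by a finite power of $\mathbb P$. Composing generic isomorphisms and their inverses along paths, we obtain for each $r\in\dom\sigma$ an isomorphism $g_r:X\to Y$ which is contained in $\approx$ and sends $r$ to $\sigma(r)$.

Choose $r_0\in\dom\sigma$ and $\ell\le\omega$ with $s\equiv_\ell r_0$ and $\ell$ as large as possible. Put $s_0=s$. Given $s_j$, let $t_j=g_{r_0}(s_j)$. If $t_j\equiv_{\ell+1}\sigma(r)$ for some $r\in\dom\sigma$, put $s_{j+1}=g_r^{-1}(t_j)$. Otherwise stop. Inductively, $s_j\equiv_\ell r_0$, $t_j\equiv_\ell\sigma(r_0)$ and $t_j\approx s$.

The $\equiv_{\ell+1}$-class of $s_0$ misses $\dom\sigma$, while the classes of the later $s_j$ meet it. Moreover $s_{j+1}\equiv_{\ell+1}s_{j'+1}$ implies $s_j\equiv_{\ell+1}s_{j'}$. So these classes are distinct, and the process stops at some $j$. Then $\sigma\cup\{(s,t_j)\}$ is a condition, and it lies in the ground model.
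\end{proof}

We define $T_*$. Put the following relations on $\Omega=3^\omega\times2^\omega$.
\begin{itemize}
\item For $s\in3^{n+1}$, let $P_s=\{(r,z)\mid s\subseteq r\}$. Let $E_s$ be the equivalence relation on $P_s$ given by equality of $z(n)$.
\item For $s\in3^n$, let $Q_s$ hold of $(r_i,z_i)_{i<3}$ iff $s^\frown i\subseteq r_i$ for each $i$ and $z_0(n)+z_1(n)+z_2(n)$ is even.
\end{itemize}
For dense $X\subseteq\Omega$, let $\mathcal A(X)$ be the structure on $X\times\kappa$ obtained by pulling these relations back along the projection. The relations are definable from the unary predicates $P_s$ and ``$z(n)=1$''. With those predicates, all the structures $X\times\kappa$ are elementarily equivalent. So the $\mathcal A(X)$ have a common complete theory $T_*$.

In any model of $T_*$, the two classes of each $E_s$ can be named $0$ and $1$ so that the $Q_s$ have the form above. The model is then a pullback along a map into $\Omega$, and is determined by the sizes of the fibres. So $T_*$ has at most $|\gamma+\omega|^{2^{\aleph_0}}$ models of size $\aleph_\gamma$. For suitable $\gamma$ this is less than $2^{\aleph_\gamma}$. By Shelah's Main Gap theorem \cite[XII 6.1]{Sh}, $T_*$ is classifiable and shallow.

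Let $\mathbb C$ be the forcing which adds Cohen reals $r_\alpha\in3^\omega$, $\alpha<\omega_1$. Its conditions are finite partial maps from $\omega_1$ to $3^{<\omega}$. In $V^{\mathbb C}$ define, for $j<2$,
\[\mathcal A_j=\mathcal A\big(\{(r_\alpha,z)\mid\alpha<\omega_1,\ z\text{ is eventually }j\}\big).\]
Call $\varepsilon:3^{<\omega}\setminus\{\emptyset\}\to2$ \emph{even} if $\sum_{i<3}\varepsilon(s^\frown i)$ is even for all $s$. In any further extension, $\mathcal A_0\cong\mathcal A_1$ iff there is an even $\varepsilon$ such that
\begin{equation}\label{eps}
\text{for every $\alpha$, }\ \varepsilon(r_\alpha\rs n)=1\text{ for all but finitely many $n$.}
\end{equation}
Indeed, given an isomorphism, let $\varepsilon(s)=1$ iff it exchanges the two classes of $E_s$. Conversely, given $\varepsilon$, add $\varepsilon(r\rs(n+1))$ to $z(n)$ modulo $2$ for every $n$.

The forcing $\mathbb S$ in the next lemma is a variant of the familiar one for covering reals by binary subtrees of $3^{<\omega}$.

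\begin{lemma}\label{pair}
In $V^{\mathbb C}$ the following hold.
\begin{enumerate}
\item $\mathcal A_0\not\cong\mathcal A_1$ in every extension by a forcing with precaliber $\aleph_1$.
\item A Knaster forcing $\mathbb S$ of size $\aleph_1$ forces $\mathcal A_0\cong\mathcal A_1$.
\end{enumerate}
Moreover $\mathbb C*\dot{\mathbb S}$ has precaliber $\aleph_1$ in $V$.
\end{lemma}
\begin{proof}
1. Suppose some condition forces that $\dot\varepsilon$ is even and satisfies (\ref{eps}). For each $\alpha$ choose an extension $p_\alpha$ and a number $m_\alpha$ such that $p_\alpha$ forces $\dot\varepsilon(r_\alpha\rs n)=1$ for all $n>m_\alpha$. There is an uncountable $Z$ on which $m_\alpha$ has a constant value $m$, and such that any finitely many $p_\alpha$, $\alpha\in Z$, have a common extension.

In $V^{\mathbb C}$ every uncountable subset of $\{r_\alpha\mid\alpha<\omega_1\}$ is somewhere dense. So there are $s$ of length at least $m$ and $\alpha_0,\alpha_1,\alpha_2\in Z$ with $s^\frown i\subseteq r_{\alpha_i}$. A common extension of the $p_{\alpha_i}$ forces $\sum_i\dot\varepsilon(s^\frown i)=3$, a contradiction.

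2. A condition in $\mathbb S$ is a triple $(m,\varepsilon,F)$. Here $\varepsilon$ is an even function on the nonempty sequences of length at most $m$, and $F\subseteq\omega_1$ is finite with the $r_\alpha\rs m$, $\alpha\in F$, distinct. An extension $(m',\varepsilon',F')$ has $m'\ge m$, $\varepsilon'\supseteq\varepsilon$, $F'\supseteq F$, and $\varepsilon'(r_\alpha\rs n)=1$ for $\alpha\in F$ and $m<n\le m'$.

Suppose at most two of a finite set of reals pass through each node of length $m$. Then $\varepsilon$ extends evenly to any height with value $1$ along all these reals, since at each node at most two of the three values are prescribed. Hence conditions with the same $(m,\varepsilon)$ are compatible, so $\mathbb S$ is Knaster. For the same reason, we can increase $m$ and add any $\alpha$ to $F$. So the generic function satisfies (\ref{eps}).

Finally, consider the conditions $(c,(m,\varepsilon,F))$ of $\mathbb C*\dot{\mathbb S}$ in which $c$ is an injection from $F$ into $3^m$. They form a dense set. Among $\aleph_1$ of them, we can find $\aleph_1$ with the same $m$ and $\varepsilon$, whose sets $F$ form a $\Delta$-system, and whose maps $c$ agree on the root. Given finitely many of these, take the union of the maps $c$. Extend its values by distinct strings of $0$'s and $1$'s of a common length. On the new levels, give $\varepsilon$ the value $0$ at sequences ending in $2$ and the value $1$ elsewhere. The result is a common extension.
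\end{proof}

\begin{theorem}\label{fail}
Let $\lambda=\lambda^{<\lambda}>\aleph_1$. There is a ccc forcing extension in which $2^{\aleph_0}=\lambda$ and, for every uncountable $\kappa<\lambda$, the relation $\cong_{T_*}$ on $2^\kappa$ is not Borel reducible to $\cong_{T_\omega}$.
\end{theorem}
\begin{proof}
We use a finite support iteration of length $\lambda$. The iterands will have precaliber $\aleph_1$ and size less than $\lambda$, and will add Cohen reals. So $2^{\aleph_0}=\lambda$ at the end. Every code for a Borel function on some $2^\kappa$, $\kappa<\lambda$, appears at an intermediate stage. By the usual bookkeeping, each such code is considered at some stage. Evaluation of codes and satisfaction of $T_\omega$ are absolute.

Suppose that in the intermediate model $V_\xi$ we consider a code for $R:2^\kappa\to2^\kappa$. In $V_\xi^{\mathbb C}$, let $x_0,x_1\in2^\kappa$ code $\mathcal A_0,\mathcal A_1$. Consider the following statement about $V_\xi^{\mathbb C}$:
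\[(*)\qquad\text{some Knaster forcing forces }R(x_0)\cong_{T_\omega}R(x_1).\]

\emph{Case 1: some $c\in\mathbb C$ forces $(*)$.} By Lemma \ref{knaster}, $c$ forces that some $\dot{\mathbb Q}$ with precaliber $\aleph_1$ and size at most $\kappa$ forces $R(x_0)\cong_{T_\omega}R(x_1)$. If neither point codes a model of $T_\omega$, the trivial forcing will do. We force with $\mathbb C$ below $c$, followed by $\dot{\mathbb Q}$. In the final model $R(x_0)\cong_{T_\omega}R(x_1)$. The part of the iteration after this copy of $\mathbb C$ has precaliber $\aleph_1$. So $x_0\not\cong_{T_*}x_1$ in the final model, by Lemma \ref{pair}(1).

\emph{Case 2: $\mathbb C$ forces that $(*)$ fails.} We force with $\mathbb C*\dot{\mathbb S}$, which has precaliber $\aleph_1$ by Lemma \ref{pair}. In the final model $x_0\cong_{T_*}x_1$. The part of the iteration after this copy of $\mathbb C$ is Knaster, and it remains so below any condition. As $(*)$ fails, $R(x_0)\not\cong_{T_\omega}R(x_1)$ in the final model.

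In either case $R$ is not a reduction.
\end{proof}

\begin{corollary}
For $\kappa=\aleph_1$, the statement that $\cong_T$ is Borel reducible to $\cong_{T'}$ for all classifiable $T$ and non-classifiable $T'$ is independent of ZFC. The same holds if $T'$ is required to be stable with OCP.
\end{corollary}
\begin{proof}
Both statements hold under CH by Corollary \ref{main}, and both fail in the model of Theorem \ref{fail}.
\end{proof}

\end{document}
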